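\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\E}{\mathrm E}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sS}{\mathsf S}
\newcommand{\sL}{\mathsf L}
\DeclareMathOperator{\dv}{div}

\title{The constant in the Ajtai--Koml\'os--Tusn\'ady matching theorem}
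\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the optimal matching of $n$ random points in the critical dimension $d=2$, where all length scales contribute equally to the cost. For every exponent $p\ge1$ and every norm, we prove that the cost divided by $(\log n/n)^{p/2}$ \emph{converges to a deterministic limit}. To our knowledge this was known only for the quadratic cost; the case $p=1$ answers a question of Talagrand. For the Euclidean norm, the limit is determined by an explicit ordinary differential equation. For strictly convex costs we also find the limit law of the matching edges. The proof adapts the coarse-graining and Lindeberg scheme that Caravenna, Sun and Zygouras introduced for directed polymers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Overview}
The \emph{random matching problem} asks for the cheapest way to pair $n$ random points with $n$ others. It is a basic model of random combinatorial optimization, and it measures how fast an empirical measure converges in Wasserstein distance. Dimension two is critical for it. Ajtai, Koml\'os and Tusn\'ady \cite{AKT84} proved that the optimal matching of two uniform samples in the unit square has total length of order $\sqrt{n\log n}$. Whether the ratio of these two quantities has a limit is a long-standing question, see \cite[Research Problem 4.3.3]{T14}.

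We prove that it does, and we compute the limit. Our starting point is the construction of the Critical 2d Stochastic Heat Flow by Caravenna, Sun and Zygouras \cite{CSZ23}. They prove convergence in a critical dimension by passing to a polynomial model in mesoscopic variables, and then replacing these variables through a Lindeberg principle. We show that the same scheme applies to matching, once the mesoscopic boxes are placed in the space of logarithmic frequencies and directions.

\subsection{The model}
Let $\Lambda=[0,1]^2$ and let $\rho$ be a measurable probability density on $\Lambda$ with
\[
0<\underline\rho\le\rho\le\overline\rho<\infty .
\]
Let $(X_i)$ and $(Y_i)$ be independent points with density $\rho$, under a probability $\bbP$. We set $\mu_n=\frac1n\sum_{i\le n}\delta_{X_i}$ and treat two problems at once:
\[
\nu_n=\rho\,\dd x,\ \ \kappa=1\quad\text{(semi-discrete)},\qquad\quad
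\nu_n=\tfrac1n\textstyle\sum_{i\le n}\delta_{Y_i},\ \ \kappa=2\quad\text{(bipartite)}.
\]
Fix a norm $\|\cdot\|$ on $\R^2$ and $p\in[1,\infty)$. The Wasserstein distance is defined by
\[
\cW_p(\mu,\nu)^p=\min_\Pi\int\|y-x\|^p\,\Pi(\dd x,\dd y),
\]
where $\Pi$ ranges over the couplings of $\mu$ and $\nu$. In the bipartite case, $n\cW_p(\mu_n,\nu_n)^p$ is the minimum of $\sum_i\|X_i-Y_{\sigma(i)}\|^p$ over permutations $\sigma$.

In dimension $d\ge3$ the edges have length of order $n^{-1/d}$. For uniform points the rescaled cost is then known to converge, by subadditivity \cite{BB13,GT21}.

\subsection{The case $d=2$}
In the plane each dyadic scale between $n^{-1/2}$ and $1$ contributes equally, and the natural length is
\begin{equation}\label{eq:eps}
\eps_n:=\sqrt{\frac{\kappa\log n}{4\pi n}} .
\end{equation}
It is classical that $\bbE[\cW_p^p]$ is of order $\eps_n^p$, see \cite{AKT84,T14,BL21}.

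For $p=2$, the Euclidean norm and $\rho\equiv1$, Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS14} predicted that $\bbE[\cW_2^2]\sim\eps_n^2$. This was proved by Ambrosio, Stra and Trevisan \cite{AST19}. The extension to H\"older densities, conjectured in \cite{BC20}, was obtained in \cite{AGT22}. These works use that the quadratic problem linearizes to the Poisson equation. For $p\ne2$ the linearized transport problem is a \emph{nonlinear} variational problem, which couples all scales. We know of no $p\in[1,\infty)\setminus\{2\}$ for which the existence of the limit has been proved.

\subsection{Main results}\label{sec:main}
The limit is described by a Gaussian model. Let $\sS=(0,1]\times[0,\pi)$, with the measure $m=\dd t\,\dd\theta/\pi$. The point $(t,\theta)$ stands for the frequencies $\pm n^{t/2}e$, where $e=e(\theta)=(\cos\theta,\sin\theta)$. Let $B$ be a real white noise on $(\sS,m)$, defined on its canonical space $\Omega$, with expectation $\E$.

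A \emph{cell} is a set $\sa=(s,t]\times A$, where $0<s<t<1$ and $A\subseteq[0,\pi)$ is an interval. For another cell $\sfb=(s',t']\times A'$ we write $\sfb\prec\sa$ if $t'<s$. Define the Gaussian vectors
\[
\Xi_\sa:=\int_\sa e\,\dd B,\qquad Z:=\Xi_\sS=\int_\sS e\,\dd B .
\]
Let $\cP$ be the linear span of the random vectors $F\,\Xi_\sa$, where $\sa$ is a cell and $F$ is a real polynomial, possibly constant, in finitely many $\Xi_\sfb$ with $\sfb\prec\sa$. Writing $v^\perp$ for the rotation of $v$ by $\pi/2$, we set
\begin{equation}\label{eq:gamma}
\gamma=\gamma(p,\|\cdot\|):=\inf_{G\in\cP}\E\big[\|Z+G^\perp\|^p\big].
\end{equation}

\begin{theorem}[Convergence of the cost]\label{th:main}
For every norm and every $p\in[1,\infty)$ we have $0<\gamma<\infty$. In both the semi-discrete and the bipartite problem,
\[
\frac{\cW_p(\mu_n,\nu_n)^p}{\eps_n^p}\ \xrightarrow[n\to\infty]{}\ \sL:=\gamma\int_\Lambda\rho(x)^{1-p/2}\,\dd x\qquad\text{in }L^1(\bbP).
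\]
\end{theorem}

\begin{theorem}[The Euclidean constant]\label{th:ode}
Let $\|\cdot\|$ be the Euclidean norm. There is a unique $u\in C^2([0,\infty))$ with $u'>0$ on $(0,\infty)$ such that
\begin{equation}\label{eq:ode}
u'(s)\,u''(s)=s\,\big(p\,u(s)-s\,u'(s)\big)^2,\qquad u(0)=1,\quad u'(0)=0,
\end{equation}
and we have
\[
\gamma=\lim_{s\to\infty}\frac{s^p}{u(s)} .
\]
Moreover $\gamma\le\Gamma(1+\frac p2)$, with equality if and only if $p=2$.
\end{theorem}

\begin{remark}
For $p=2$ we have $u(s)=1+s^2$ and $\gamma=1$, in agreement with \cite{AST19}. The value $\Gamma(1+\frac p2)=\E|Z|^p$ is the cost of the flux given by the Poisson equation, so this flux is suboptimal at leading order whenever $p\neq2$. For $p=1$ and $\rho\equiv1$ we obtain
\[
\lim_{n\to\infty}\frac1{\sqrt{n\log n}}\;\bbE\Big[\min_\sigma\sum_{i\le n}|X_i-Y_{\sigma(i)}|\Big]=\frac{\gamma}{\sqrt{2\pi}} .
\]
A numerical integration of \eqref{eq:ode}, not used in the proofs, gives $\gamma\approx0.85$. The limit above is then about $0.34$.
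\end{remark}

\begin{theorem}[Law of the edges]\label{th:edges}
Let $p>1$ and let the norm be strictly convex. Let $J$ be the unique minimizer of $\E\|J\|^p$ in the $L^p$ closure of $\{Z+G^\perp:G\in\cP\}$. Let $\Pi_n$ be an optimal coupling of $\mu_n$ and $\nu_n$. Then the law of $(y-x)/\eps_n$ under $\Pi_n$ converges weakly, in probability, to the law of $J/\sqrt{\rho(X)}$, where $X$ has density $\rho$ and is independent of $J$.
\end{theorem}

The proofs are given in Section~\ref{sec:proofs}. They have four ingredients:
\begin{itemize}
\item[\bf A.] \emph{Coarse-graining}, which produces test functions whose gradients are polynomials in finitely many mesoscopic variables;
\item[\bf B.] a \emph{Lindeberg replacement} of these variables by Gaussian ones;
\item[\bf C.] \emph{duality} in the limit model, which makes the upper and lower bounds meet;
\item[\bf D.] a \emph{Bellman function}, which gives the Euclidean constant.
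\end{itemize}
We obtain no rate of convergence. We also do not treat $p=\infty$, where the order of magnitude is different \cite{LS89}.

\subsection{Related literature}

\subsubsection*{Coarse-graining and the Lindeberg principle}
Steps A and B follow the plan of \cite{CSZ23}. As there, the coarse-grained model is a polynomial which depends on the microscopic scale only through its arguments. Its factors are required to be well separated, and it is refined only after the limit $n\to\infty$. There are two differences. An optimal cost has no explicit chaos expansion to truncate, so we trap it between two coarse-grained models and close the gap by duality. On the other hand, our replacement step is easier: a given point sees only boundedly many variables, and the classical Lindeberg theorem is enough.

\subsubsection*{The PDE approach to matching}
Smoothing by the heat flow and transporting along a Dacorogna--Moser flow \cite{DM90} are taken from \cite{AST19}; see \cite{Led17} for general exponents. For $p=1$ we use a Lipschitz truncation with an almost optimal constant, in the spirit of M\"uller \cite{M99}.

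\subsubsection*{Martingales and separated scales}
Functions with widely separated frequencies behave like martingales, and Fourier multipliers act on them as martingale transforms. This idea goes back to Bourgain \cite{Bou83}, see also \cite{GMS10}, and it underlies the definition of $\cP$. Step D is an instance of Burkholder's method \cite{Bur84}. Scale-by-scale homogenization has been applied to other critical planar problems in \cite{CMOW22,OPW25}.

\subsection{Structure of the paper}
\begin{itemize}
\item Section~\ref{sec:outline} outlines the proof and Section~\ref{sec:tools} collects standard tools.
\item Section~\ref{sec:cg} defines the coarse-grained model and states its approximation properties, which are proved in Section~\ref{sec:mom}.
\item Section~\ref{sec:dual} establishes duality for \eqref{eq:gamma}.
\item Section~\ref{sec:proofs} proves the three main theorems.
\item The appendices contain the truncation lemma and the analysis of \eqref{eq:ode}.
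\end{itemize}

\subsection*{Notation}
We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_*$ for the dual norm of $\|\cdot\|$. Lebesgue norms are $\|\cdot\|_q$ for functions and $\|\cdot\|_{L^q}$ for random variables, and $q'$ is the exponent conjugate to $q$. We set $\Phi(z)=\|z\|^p$ and denote Legendre transforms by a star. Constants $c,C$ never depend on $n$ or $x$. ``With high probability'' means with probability tending to $1$.

\section{Proof outline}\label{sec:outline}

This section is informal. Let $\rho\equiv1$. The rescaled cost is close to the minimum of $\int\Phi(j)$ over vector fields with $\dv j=(\mu_n-\nu_n)/\eps_n$, after a slight smoothing. Such fields have the form $j=w_n+(\nabla f)^\perp$, where $w_n$ is the gradient solution and $f$ is a free stream function.

\subsection*{A heuristic calculation}
Let $U(t,\xi)$ be the cost of carrying a mean flux $\xi$, once the finest fraction $t$ of the logarithmic scales has been optimized. Add a thin band of coarser frequencies. A wave with direction $e$ prescribes the flux along $e$ and leaves it free along $e^\perp$. With $M=D^2U$, we therefore expect
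\begin{equation}\label{eq:pde}
\partial_tU=\frac12\int_0^\pi\min_{\alpha\in\R}\big\langle M(e+\alpha e^\perp),e+\alpha e^\perp\big\rangle\,\frac{\dd\theta}\pi=\frac12\sqrt{\det D^2U},\qquad U(0,\cdot)=\Phi .
\end{equation}
Equation \eqref{eq:ode} describes the radial self-similar solutions of \eqref{eq:pde}.

\subsection*{A. Coarse-graining}
For a cell $\sa$, let $\phi_\sa$ be the part of the potential of $w_n$ with frequencies in $\sa$, and let $\Theta_\sa=\nabla\phi_\sa$. If $F$ is a polynomial in variables $\Theta_\sfb$ with $\sfb\prec\sa$, then $F$ varies much more slowly than $\phi_\sa$. Hence $\nabla(F\phi_\sa)\approx F\,\Theta_\sa$.

\subsection*{B. Lindeberg replacement}
At a fixed point, the variables $\Theta_\sa$ can be replaced by $\Xi_\sa$. Every $G\in\cP$ is thus approximately the value of a gradient $\nabla f_n$. We use $f_n$ as a stream function for the upper bound, and as a Kantorovich potential for the lower bound.

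\subsection*{C. Duality}
By martingale representation, every centred random vector is a stochastic integral. Splitting the integrand along $e$ and $e^\perp$ gives a Helmholtz decomposition on $\Omega$. It shows that the dual optimizer of \eqref{eq:gamma} is a limit of elements of $\cP$, so the two bounds agree. The existence of the limit follows without any information on its value.

\subsection*{D. Bellman function}
For the Euclidean norm we construct a smooth solution of \eqref{eq:pde}. It\^o's formula, applied to it and to its Legendre transform, bounds $\gamma$ from both sides.

\section{Notation and tools}\label{sec:tools}

\subsection{Smoothing}
We regard $\Lambda$ as a subset of the torus $\T=(\R/2\Z)^2$ and extend $\rho$ by zero. Let $\mathcal R$ be the group of the four maps $(x_1,x_2)\mapsto(\pm x_1,\pm x_2)$. For a measure $\mu$ on $\Lambda$ and $x\in\Lambda$, set
\[
\tau:=\frac{\sqrt{\log n}}n,\qquad P_\tau(x):=\frac14\sum_{k\in\Z^2}e^{-\pi^2\tau|k|^2+i\pi k\cdot x},\qquad\mu^\tau(x):=\sum_{r\in\mathcal R}(P_\tau*\mu)(rx).
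\]
This is the Neumann heat flow on $\Lambda$. In particular $\underline\rho\le\rho^\tau\le\overline\rho$ and $\rho^\tau\to\rho$ in $L^1(\Lambda)$.

If $\mu$ is a probability, then $\mu^\tau$ is a smooth positive density. It is obtained by adding a centred Gaussian vector of covariance $2\tau I$ and folding the result back into $\Lambda$. Folding is $1$-Lipschitz. Hence every coupling $\Pi$ of $\mu,\nu$ yields a coupling $\Pi^\tau$ of $\mu^\tau,\nu^\tau$, in which each endpoint has been moved by $O(\sqrt\tau)$ in every $L^q$, $q<\infty$. By the triangle inequality,
\begin{equation}\label{eq:smooth}
\big|\cW_p(\mu_n,\nu_n)-\cW_p(\mu_n^\tau,\nu_n^\tau)\big|\le C\sqrt\tau=o(\eps_n).
\end{equation}

\subsection{Transport along a flux}
\begin{lemma}\label{lem:flux}
Let $\rho_0,\rho_1$ be smooth positive probability densities on $\Lambda$, and let $\rho_t=(1-t)\rho_0+t\rho_1$. Let $j$ be a smooth vector field on $\Lambda$, tangent to each side, with $\dv j=\rho_0-\rho_1$. Then
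\[
\cW_p(\rho_0,\rho_1)\le\int_0^1\Big(\int_\Lambda\|j\|^p\rho_t^{1-p}\,\dd x\Big)^{1/p}\dd t .
\]
\end{lemma}
\begin{proof}
The flow $T_t$ of the field $j/\rho_t$ preserves $\Lambda$. Since $\partial_t\rho_t+\dv j=0$, it pushes $\rho_0$ to $\rho_t$. Apply Minkowski's inequality in $L^p(\rho_0)$ to $T_1x-x=\int_0^1(j/\rho_t)(T_tx)\,\dd t$.
\end{proof}

\subsection{Linear statistics}
Let $\sigma$ be one of the signed measures $\nu_n-\mu_n$, $\rho-\mu_n$, $\rho-\nu_n$. By Bernstein's inequality, for every $q<\infty$ and every bounded $h$ on $\T$,
\begin{equation}\label{eq:bern}
\Big\|\int h\,\dd\sigma\Big\|_{L^q}\le C_q\big(n^{-1/2}\|h\|_2+n^{-1}\|h\|_\infty\big).
\end{equation}
Since $\|P_\tau\|_2\le C\tau^{-1/2}$ and $\|P_\tau\|_\infty\le C\tau^{-1}$, this gives
\begin{equation}\label{eq:dens}
\sup_{x\in\Lambda}\Big(\|\mu_n^\tau(x)-\rho^\tau(x)\|_{L^q}+\|\nu_n^\tau(x)-\rho^\tau(x)\|_{L^q}\Big)\le C_q(n\tau)^{-1/2}\longrightarrow0 .
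\end{equation}

\section{Coarse-graining}\label{sec:cg}

\subsection{Coarse-grained disorder variables}
For a cell $\sa$, let $D_\sa$ be the set of $k\in\Z^2$ of the form $\pm n^{t/2}e(\theta)$ with $(t,\theta)\in\sa$. Set also $D_\sS=\Z^2\setminus\{0\}$.

\begin{definition}[Coarse-grained disorder]
If $\sa$ is a cell or $\sa=\sS$, we define on $\T$
\[
g_\sa(x):=\frac14\sum_{k\in D_\sa}\frac{e^{-\pi^2\tau|k|^2}}{\pi^2|k|^2}\,e^{i\pi k\cdot x},\qquad
\phi_\sa:=\frac1{\eps_n}\,g_\sa*(\nu_n-\mu_n),\qquad\Theta_\sa:=\nabla\phi_\sa .
\]
\end{definition}

These functions are real, because $D_\sa=-D_\sa$. The function $\sum_{r\in\mathcal R}\phi_\sS(rx)$ is even across each side of $\Lambda$. Its gradient
\[
w_n(x):=\sum_{r\in\mathcal R}r\,\Theta_\sS(rx)
\]
is therefore tangent to each side, and it satisfies
\begin{equation}\label{eq:div}
\eps_n\dv w_n=\mu_n^\tau-\nu_n^\tau\qquad\text{on }\Lambda .
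\end{equation}

\subsection{Coarse-grained model}

\begin{definition}[Coarse-grained model]
Fix cells $\sa_1,\dots,\sa_\ell$, with $\sa_i=(s_i,t_i]\times A_i$. A \emph{coarse-grained model} is a function
\[
\cG(x\,|\,\vartheta)=\sum_{i=1}^\ell F_i(x,\vartheta)\,\vartheta_i,\qquad x\in\Lambda,\quad\vartheta=(\vartheta_1,\dots,\vartheta_\ell)\in(\R^2)^\ell,
\]
where $F_i$ is a real polynomial in those $\vartheta_j$ for which $\sa_j\prec\sa_i$, with coefficients in $C_c^\infty((0,1)^2)$. With $\Theta=(\Theta_{\sa_i})_{i\le\ell}$ and $\Xi=(\Xi_{\sa_i})_{i\le\ell}$, its \emph{potential} and its \emph{Gaussian version} are
\[
f_n(x):=\sum_{i=1}^\ell F_i\big(x,\Theta(x)\big)\,\phi_{\sa_i}(x),\qquad
\widehat\cG(x):=\cG\big(x\,\big|\sqrt{\rho(x)}\,\Xi\big).
\]
\end{definition}

The model $\cG$ does not depend on $n$. The potential $f_n$ is smooth and compactly supported in $(0,1)^2$, and we extend it by zero to $\R^2$.

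\begin{lemma}\label{lem:dense}
Let $1\le q<\infty$, let $G$ belong to the $L^q$ closure of $\cP$, and let $a:\Lambda\to\R$ be bounded and measurable. Then $a(x)G$ is a limit in $L^q(\Lambda\times\Omega)$ of Gaussian versions of coarse-grained models.
\end{lemma}
\begin{proof}
We may assume that $G=\sum_iF_i(\Xi)\,\Xi_{\sa_i}\in\cP$. Then $a(x)G$ has the form of $\widehat\cG(x)$, with the polynomials $a\rho^{-1/2}F_i(\vartheta/\sqrt\rho)$. Their coefficients are bounded measurable functions of $x$. Approximate these in $L^q(\Lambda)$ by functions in $C_c^\infty((0,1)^2)$.
\end{proof}

\subsection{Coarse-graining approximation}

\begin{theorem}[Coarse-graining]\label{th:cg}
Fix a coarse-grained model and let $\bar t=\max_it_i<1$.
\begin{itemize}
\item[(i)] There is $c>0$ such that, for every $q<\infty$,
\[
\sup_{x\in\Lambda}\big\|\nabla f_n(x)-\cG(x\,|\,\Theta(x))\big\|_{L^q}\le C_q\,n^{-c}.
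\]
\item[(ii)] For every $\delta>0$, with high probability $\|\nabla f_n\|_\infty\le n^\delta$ and $\|\nabla^2f_n\|_\infty\le n^{\bar t/2+\delta}$.
\item[(iii)] For every continuous $H:\R^2\times\R^2\times[0,\infty)^2\to\R$ of polynomial growth,
\[
\int_\Lambda H\big(w_n,\nabla f_n,\mu_n^\tau,\nu_n^\tau\big)\,\dd x\ \longrightarrow\ \int_\Lambda\E\Big[H\big(\sqrt\rho\,Z,\widehat\cG,\rho,\rho\big)\Big]\dd x\qquad\text{in }L^2(\bbP).
\]
\end{itemize}
\end{theorem}

\section{Moment estimates for coarse-grained disorder}\label{sec:mom}

\subsection{Higher moments}
\begin{lemma}\label{lem:mom}
Let $q<\infty$ and let $\sa=(s,t]\times A$ be a cell. Uniformly in $x\in\T$,
\[
\|\Theta_\sS(x)\|_{L^q}\le C,\qquad\|\Theta_\sa(x)\|_{L^q}\le C,\qquad\|\phi_\sa(x)\|_{L^q}\le Cn^{-s/2},
\]
and $\|\nabla^j\phi_\sa(x)\|_{L^q}\le Cn^{(j-1)t/2}$ for $j=2,3$. The same bounds hold if $\nu_n-\mu_n$ is replaced by $\rho-\mu_n$ or $\rho-\nu_n$.
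\end{lemma}
\begin{proof}
By \eqref{eq:bern} and \eqref{eq:eps},
\[
\|\nabla^j\phi_\sa(x)\|_{L^q}\le C(\log n)^{-1/2}\big(\|\nabla^jg_\sa\|_2+n^{-1/2}\|\nabla^jg_\sa\|_\infty\big).
\]
We bound the first norm by Parseval's identity, and the second by the sum of the absolute values of the Fourier coefficients. For cells and for $\sa=\sS$ this gives
\begin{equation}\label{eq:g1}
\|\nabla g_\sa\|_2\le C\sqrt{\log n},\qquad\|\nabla g_\sa\|_\infty\le C\tau^{-1/2}\le C\sqrt n .
\end{equation}
For cells it also gives $\|g_\sa\|_2\le Cn^{-s/2}$ and $\|g_\sa\|_\infty\le C\log n$. For $j=2,3$ it gives $\|\nabla^jg_\sa\|_2\le Cn^{(j-1)t/2}$ and $\|\nabla^jg_\sa\|_\infty\le Cn^{jt/2}$. Since $s<t<1$, the claims follow.
\end{proof}

\subsection{Second moments}
\begin{lemma}\label{lem:cov}
Let each of $\sa,\sfb$ be a cell or $\sS$. As $n\to\infty$:
\begin{itemize}
\item[(a)] $\bbE[\Theta_\sa(x)\otimes\Theta_\sfb(x)]\to\rho(x)\,\E[\Xi_\sa\otimes\Xi_\sfb]$ in $L^1(\T,\dd x)$;
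\item[(b)] $\bbE[\Theta_\sa(x)\otimes\Theta_\sfb(x')]\to0$ for all $x\ne x'$;
\item[(c)] $\bbE|\Theta_\sa(x)|^2\to0$ for all $x\in\T\setminus\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
Set $K_\sa=(4\pi/\log n)^{1/2}\nabla g_\sa$, which is bounded in $L^2(\T)$ by \eqref{eq:g1}. For both values of $\kappa$,
\begin{equation}\label{eq:cov}
\bbE[\Theta_\sa(x)\otimes\Theta_\sfb(x')]=\int K_\sa(x-y)\otimes K_\sfb(x'-y)\rho(y)\,\dd y-(K_\sa*\rho)(x)\otimes(K_\sfb*\rho)(x').
\end{equation}
By Parseval's identity,
\begin{equation}\label{eq:pars}
\int_\T K_\sa\otimes K_\sfb=\frac1{\pi\log n}\sum_{k\in D_\sa\cap D_\sfb}\frac{k\otimes k}{|k|^4}\,e^{-2\pi^2\tau|k|^2}\ \longrightarrow\ \int_{\sa\cap\sfb}e\otimes e\,\dd m=\E[\Xi_\sa\otimes\Xi_\sfb].
\end{equation}
Indeed, replacing the exponential by the indicator of $|k|\le\sqrt n$ changes the sum by $O(\log\log n)$. Replacing the sum by an integral over $|k|\ge1$ changes it by $O(1)$. Finally $|k|^{-2}\dd k=\frac12\log n\,\dd t\,\dd\theta$, and each $(t,\theta)$ represents two frequencies.

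Next we show that $K_\sa$ concentrates at the origin. Its Fourier coefficients are a constant multiple of
\[
(\log n)^{-1/2}\,\frac k{|k|^2}\,e^{-\pi^2\tau|k|^2}\,\mathbf 1_{D_\sa}(k).
\]
Shift $k$ by a unit vector. The factor $k|k|^{-2}e^{-\pi^2\tau|k|^2}$ changes by $O(|k|^{-2})$, uniformly in $\tau$. The indicator changes only within distance $1$ of at most two circles centred at the origin and two lines through it. The sum of $|k|^{-2}$ over such $k\ne0$ is bounded. By Parseval's identity again, $\|(e^{i\pi x_j}-1)K_\sa\|_2^2\le C/\log n$ for $j=1,2$. Therefore
\begin{equation}\label{eq:conc}
\int_{\mathrm{dist}(x,0)>\delta}|K_\sa(x)|^2\,\dd x\longrightarrow0\qquad\text{for every }\delta>0 .
\end{equation}
In particular $\|K_\sa\|_1\to0$, so the last term of \eqref{eq:cov} tends to zero uniformly. Claims (b) and (c) now follow from \eqref{eq:conc} and the Cauchy--Schwarz inequality. Claim (a) follows from \eqref{eq:pars} and the bound
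\[
\Big\|(K_\sa\otimes K_\sfb)*\rho-\rho\int K_\sa\otimes K_\sfb\Big\|_1\le\int|K_\sa(y)|\,|K_\sfb(y)|\,\|\rho(\cdot-y)-\rho\|_1\,\dd y .
\]
Its right side vanishes in the limit, by \eqref{eq:conc} and the continuity of translations in $L^1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:cg}}
(i) Write $\tilde F_i(x)=F_i(x,\Theta(x))$. By the chain rule, Lemma~\ref{lem:mom} and H\"older's inequality,
\begin{equation}\label{eq:F}
\|\nabla^k\tilde F_i(x)\|_{L^q}\le C\Big(1+\sum_{j:\,\sa_j\prec\sa_i}n^{kt_j/2}\Big),\qquad k=0,1,2 .
\end{equation}
We have $\nabla f_n-\cG(\cdot\,|\,\Theta)=\sum_i\phi_{\sa_i}\nabla\tilde F_i$. The $i$-th term has $L^q$ norm at most
\[
Cn^{-s_i/2}\Big(1+\sum_{j:\,\sa_j\prec\sa_i}n^{t_j/2}\Big).
\]
This is $O(n^{-c})$, because $s_i>0$ and $t_j<s_i$.

(ii) By Lemma~\ref{lem:mom}, \eqref{eq:F} and the Leibniz rule, $\|\nabla f_n(x)\|_{L^q}\le C_q$ and $\|\nabla^2f_n(x)\|_{L^q}\le C_qn^{\bar t/2}$ for all $q$. Moreover $\nabla f_n$ and $\nabla^2f_n$ have Lipschitz constants at most $n^{C_0}$ deterministically, where $C_0$ depends only on the model. Any compactly supported Lipschitz function $v$ on $\R^2$ satisfies
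\[
\|v\|_\infty^{q+2}\le C_q\,\mathrm{Lip}(v)^2\,\|v\|_q^q .
\]
Take $q$ large and apply Markov's inequality to $\|v\|_q^q$, for $v=\nabla f_n$ and $v=\nabla^2f_n$.

(iii) It is enough to show that every subsequence has a further subsequence along which the claim holds. So we may assume that the convergence in Lemma~\ref{lem:cov}(a), for the cells of the model and for $\sS$, holds almost everywhere. We may assume the same for $\rho^\tau\to\rho$.

Fix $x\ne x'$ in $(0,1)^2$ outside the exceptional null set. The vector $(\Theta_\sS(x),\Theta(x),\Theta_\sS(x'),\Theta(x'))$ is a sum of $n$ i.i.d.\ centred vectors. By \eqref{eq:g1}, each summand is bounded by $C(\log n)^{-1/2}$. Lindeberg's theorem and Lemma~\ref{lem:cov}(a),(b) show that the vector converges in law to
\[
\big(\sqrt{\rho(x)}\,(Z,\Xi),\ \sqrt{\rho(x')}\,(Z',\Xi')\big),
\]
where $(Z',\Xi')$ is an independent copy of $(Z,\Xi)$.

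For $r\in\mathcal R$ different from the identity we have $rx\notin\Lambda$. Hence $w_n(x)-\Theta_\sS(x)\to0$ in probability, by Lemma~\ref{lem:cov}(c). Let $H_n(x)$ and $\bar H(x)$ denote the two integrands in (iii). Using also (i) and \eqref{eq:dens}, we see that $(H_n(x),H_n(x'))$ converges in law to a pair of independent variables with means $\bar H(x)$ and $\bar H(x')$.

All moments of $H_n(x)$ are bounded uniformly in $n$ and $x$. Hence $\bbE[H_n(x)]\to\bar H(x)$ and $\bbE[H_n(x)H_n(x')]\to\bar H(x)\bar H(x')$, boundedly and almost everywhere. Integrating over $x$ and $x'$ proves (iii).\qed

\section{Duality for the limit model}\label{sec:dual}

Let $\cF_t$ be the completed $\sigma$-field generated by $B$ on $(0,t]\times[0,\pi)$. We view $B$ as a cylindrical Brownian motion. We use the martingale representation theorem, together with the Burkholder--Davis--Gundy inequalities, in the following form. For $1<q<\infty$, every $V\in L^q(\Omega;\R^2)$ can be written as
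\[
V=\E[V]+\int_\sS h\,\dd B,\qquad h\text{ predictable and $\R^2$-valued},\qquad\E\Big(\int|h|^2\dd m\Big)^{q/2}<\infty .
\]
If $V'\in L^{q'}$ has integrand $h'$, then
\begin{equation}\label{eq:ito}
\E[V\cdot V']=\E[V]\cdot\E[V']+\E\int h\cdot h'\,\dd m .
\end{equation}

\begin{lemma}[Helmholtz decomposition]\label{lem:helm}
Let $1<q<\infty$. Let $V\in L^q(\Omega;\R^2)$ be centred, with $\E[V\cdot G^\perp]=0$ for all $G\in\cP$. Then $V=\int\beta\,e\,\dd B$ for a real predictable $\beta$, and $V$ belongs to the $L^q$ closure of $\cP$.
\end{lemma}
\begin{proof}
Let $h$ be the integrand of $V$. For a generator $F\,\Xi_\sa=\int F\mathbf 1_\sa e\,\dd B$ of $\cP$, with $\sa=(s,t]\times A$, the assumption and \eqref{eq:ito} give
\[
\E\Big[F\int_\sa h\cdot e^\perp\,\dd m\Big]=0 .
\]
The variables $\Xi_\sfb$ with $\sfb\prec\sa$ generate $\cF_s$. Indeed, $B(\sfb)$ is the $L^2$ limit of $\sum_le(\theta_l)\cdot\Xi_{\sfb_l}$ along finer and finer angular partitions $(\sfb_l)$ of $\sfb$, where $\theta_l$ is an angle in $\sfb_l$.

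Polynomials in a Gaussian family are dense in $L^{q'}$ of the $\sigma$-field that it generates. So $F$ may be replaced by the indicator of any $E\in\cF_s$. The sets $E\times\sa$ form a $\pi$-system which generates the predictable $\sigma$-field on $\Omega\times(0,1)\times[0,\pi)$. Hence $h\cdot e^\perp=0$ almost everywhere, that is, $h=\beta e$.

Now let $V'\in L^{q'}$ satisfy $\E[V'\cdot G]=0$ for all $G\in\cP$. The same argument shows that its integrand satisfies $h'\cdot e=0$. Then $h\cdot h'=0$, and $\E[V\cdot V']=0$ by \eqref{eq:ito}. By the Hahn--Banach theorem, $V$ lies in the closure of $\cP$.
\end{proof}

\begin{proposition}[Dual optimizer]\label{prop:dual}
Let $q=p'$ if $p>1$, and $q=2$ if $p=1$. There is a random vector $G_\star=\int\beta e\,\dd B$ in the $L^q$ closure of $\cP$ such that $\E[G_\star\cdot G^\perp]=0$ for all $G\in\cP$ and
\begin{equation}\label{eq:dual}
\E\big[Z\cdot G_\star-\Phi^*(G_\star)\big]\ge\gamma .
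\end{equation}
For $p=1$ this means that $\|G_\star\|_*\le1$ almost surely and $\E[Z\cdot G_\star]\ge\gamma$.
\end{proposition}
\begin{proof}
The number $\gamma^{1/p}$ is the distance from $Z$ to the subspace $\{G^\perp:G\in\cP\}$ in $L^p(\Omega;(\R^2,\|\cdot\|))$. By the Hahn--Banach theorem there is $V$ such that
\[
\big\|\,\|V\|_*\big\|_{L^{p'}}\le1,\qquad\E[Z\cdot V]=\gamma^{1/p},\qquad\E[V\cdot G^\perp]=0\quad\text{for all }G\in\cP .
\]
The symmetry $B\mapsto-B$ preserves $\cP$ and changes the sign of $Z$. Hence $\frac12(V(B)-V(-B))$ has the same three properties, and we may assume that $V$ is centred. Lemma~\ref{lem:helm} then applies to $V$.

Set $G_\star=p\,\gamma^{(p-1)/p}V$ for $p>1$, and $G_\star=V$ for $p=1$. In both cases $\E[Z\cdot G_\star]=p\gamma$. For $p>1$ we have $\Phi^*(g)=(p-1)(\|g\|_*/p)^{p'}$, so $\E[\Phi^*(G_\star)]\le(p-1)\gamma$. For $p=1$ we have $\Phi^*(G_\star)=0$.
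\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:main}}
Clearly $\gamma\le\E\|Z\|^p<\infty$. Positivity follows from the equivalence of norms and Theorem~\ref{th:ode}, whose proof does not use the present subsection.

Write $\mathsf C_n=\eps_n^{-p}\cW_p(\mu_n,\nu_n)^p$. We prove that
\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}\bbE[\mathsf C_n]\le\sL,\qquad\bbP(\mathsf C_n<\sL-\delta)\to0\quad\text{for all }\delta>0 .
\end{equation}
This is enough, since $\mathsf C_n\ge0$ and $\bbE|\mathsf C_n-\sL|=\bbE[\mathsf C_n-\sL]+2\,\bbE[(\sL-\mathsf C_n)_+]$.

\medskip\noindent\textbf{Upper bound.}
Fix $\eta\in(0,1)$. To keep the densities away from zero, set
\[
\tilde\mu=(1-\eta)\mu_n^\tau+\eta\rho^\tau,\qquad\tilde\nu=(1-\eta)\nu_n^\tau+\eta\rho^\tau .
\]
Let $w_n'$ be defined like $w_n$, with $\rho-\mu_n$ in place of $\nu_n-\mu_n$. Apply Lemma~\ref{lem:flux} to $\mu_n^\tau$ and $\tilde\mu$, with $j=\eta\eps_nw_n'$. Here $\rho_t\ge t\eta\underline\rho$ and $\int_0^1t^{1/p-1}\dd t=p$, so
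\[
\cW_p(\mu_n^\tau,\tilde\mu)\le C\eta^{1/p}\eps_n\|w_n'\|_p .
\]
The same argument applies to $\nu_n^\tau$ and $\tilde\nu$. By Lemma~\ref{lem:mom},
\begin{equation}\label{eq:ends}
\big\|\cW_p(\mu_n^\tau,\tilde\mu)\big\|_{L^p}+\big\|\cW_p(\nu_n^\tau,\tilde\nu)\big\|_{L^p}\le C\eta^{1/p}\eps_n ,
\end{equation}
with $C$ independent of $\eta$.

Now fix a coarse-grained model and let $j=(1-\eta)\eps_n(w_n+(\nabla f_n)^\perp)$. This field is tangent to the sides of $\Lambda$, and $\dv j=\tilde\mu-\tilde\nu$ by \eqref{eq:div}. Lemma~\ref{lem:flux} gives
\[
\frac{\cW_p(\tilde\mu,\tilde\nu)^p}{\eps_n^p}\le(1-\eta)^p\int_\Lambda\big\|w_n+(\nabla f_n)^\perp\big\|^p\,\max\big\{\eta\underline\rho,\ (1-\eta)\min(\mu_n^\tau,\nu_n^\tau)\big\}^{1-p}\,\dd x .
\]
By Theorem~\ref{th:cg}(iii), the expectation of the right side has a limit, which is at most
\[
\int_\Lambda\E\big\|\sqrt\rho\,Z+\widehat\cG^\perp\big\|^p\,\rho^{1-p}\,\dd x .
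\]
Given $G\in\cP$, Lemma~\ref{lem:dense} allows us to let $\widehat\cG$ tend to $\sqrt\rho\,G$ in $L^p$. The last integral then tends to $\E\|Z+G^\perp\|^p\int\rho^{1-p/2}$. Take the infimum over $G$. Together with \eqref{eq:smooth} and \eqref{eq:ends}, this gives
\[
\limsup_{n\to\infty}\bbE[\mathsf C_n]^{1/p}\le\sL^{1/p}+C\eta^{1/p}.
\]
Letting $\eta\downarrow0$ proves the first claim in \eqref{eq:goal}.

\medskip\noindent\textbf{Lower bound for $p>1$.}
Let $\Pi_n$ be an optimal coupling of $\mu_n$ and $\nu_n$. Let $\Pi_n^\tau$ be its smoothed version from Section~\ref{sec:tools}, and write $z=(y-x)/\eps_n$. Since $\sqrt\tau=o(\eps_n)$,
\begin{equation}\label{eq:Cn}
\Big(\int\Phi(z)\,\dd\Pi_n^\tau\Big)^{1/p}=\mathsf C_n^{1/p}+o(1),
\end{equation}
with a deterministic bound on the error. By the upper bound, this quantity is bounded in probability.

For later use we perturb the cost by a bounded continuous function $\chi$ on $\R^2$. Set $\Psi=\Phi+\chi$. Then $\Psi^*$ is continuous and $|\Psi^*-\Phi^*|\le\|\chi\|_\infty$.

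Fix a coarse-grained model. By \eqref{eq:div},
\[
\int_\Lambda\nabla f_n\cdot w_n\,\dd x=\int\frac{f_n(y)-f_n(x)}{\eps_n}\,\dd\Pi_n^\tau .
\]
Let $b=\min(p-1,1)>0$. Interpolating between the first and second order Taylor bounds,
\[
\Big|\frac{f_n(y)-f_n(x)}{\eps_n}-\nabla f_n(x)\cdot z\Big|\le r_n|z|^{1+b},\qquad r_n:=2\|\nabla f_n\|_\infty^{1-b}\big(\eps_n\|\nabla^2f_n\|_\infty\big)^b .
\]
Since $\bar t<1$, Theorem~\ref{th:cg}(ii) shows that $r_n\to0$ in probability. We also have $|z|^{1+b}\le C(1+\Phi(z))$, and $\nabla f_n\cdot z\le\Psi(z)+\Psi^*(\nabla f_n)$. Therefore
\[
\int\Psi(z)\,\dd\Pi_n^\tau\ge\int_\Lambda\big(\nabla f_n\cdot w_n-\mu_n^\tau\,\Psi^*(\nabla f_n)\big)\,\dd x-o_{\bbP}(1).
\]
By Theorem~\ref{th:cg}(iii), the right side converges in probability to
\[
\int_\Lambda\E\big[\sqrt\rho\,Z\cdot\widehat\cG-\rho\,\Psi^*(\widehat\cG)\big]\dd x .
\]
This is a continuous functional of $\widehat\cG\in L^{p'}(\Lambda\times\Omega)$. By Lemma~\ref{lem:dense} and Proposition~\ref{prop:dual}, we can let $\widehat\cG$ tend to $aG_\star$, where $a=\rho^{-(p-1)/2}$. We conclude that for every $\delta>0$, with high probability,
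\begin{equation}\label{eq:lower}
\int(\Phi+\chi)(z)\,\dd\Pi_n^\tau\ge L(\chi)-\delta,\qquad
L(\chi):=\int_\Lambda\E\big[\sqrt\rho\,Z\cdot aG_\star-\rho\,(\Phi+\chi)^*(aG_\star)\big]\dd x .
\end{equation}
Since $\Phi^*$ is homogeneous of degree $p'$, \eqref{eq:dual} gives
\[
L(0)=\E\big[Z\cdot G_\star-\Phi^*(G_\star)\big]\int_\Lambda\rho^{1-p/2}\,\dd x\ \ge\ \sL .
\]
Together with \eqref{eq:Cn}, this proves the second claim in \eqref{eq:goal}.

\medskip\noindent\textbf{Lower bound for $p=1$.}
Fix $\lambda,\delta\in(0,1)$. Choose a model with $\|\widehat\cG-G_\star\|_{L^2(\Lambda\times\Omega)}\le\delta$, and set $v_n=(\|\nabla f_n\|_*-1)_+$. Recall that $\|G_\star\|_*\le1$. By Theorem~\ref{th:cg}(iii), with high probability,
\[
\int_\Lambda\nabla f_n\cdot w_n\,\dd x\ge\sL-C\delta,\qquad\|v_n\|_2\le C\delta,\qquad\|w_n\|_2\le C,
\]
where $C$ does not depend on the model. Let $\tilde f_n$ be the $(1+\lambda)$-Lipschitz function given by Lemma~\ref{lem:trunc}. By \eqref{eq:div},
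\[
(1+\lambda)\frac{\cW_1(\mu_n^\tau,\nu_n^\tau)}{\eps_n}\ge\int_\Lambda\nabla\tilde f_n\cdot w_n\,\dd x\ge\int_\Lambda\nabla f_n\cdot w_n\,\dd x-C_\lambda\|v_n\|_2\|w_n\|_2 .
\]
With high probability the right side is at least $\sL-C_\lambda'\delta$. Recall \eqref{eq:smooth}, and choose first $\lambda$ and then $\delta$ small. This completes the proof of \eqref{eq:goal}.\qed

\subsection{Proof of Theorem~\ref{th:edges}}
The function $\Phi$ is now strictly convex, so $\Phi^*$ is of class $C^1$. The minimizer $J$ exists by reflexivity of $L^p$, and it is unique by strict convexity. By Proposition~\ref{prop:dual},
\[
\E[J\cdot G_\star]=\E[Z\cdot G_\star]\ge\E[\Phi(J)]+\E[\Phi^*(G_\star)].
\]
So Young's inequality is an equality almost surely, which means that $J=\nabla\Phi^*(G_\star)$. By homogeneity, $\nabla\Phi^*(aG_\star)=J/\sqrt\rho$.

Let $\chi$ be bounded and Lipschitz, and let $t\in\R$. Apply \eqref{eq:lower} to $t\chi$. By \eqref{eq:Cn} and Theorem~\ref{th:main}, $\int\Phi(z)\,\dd\Pi_n^\tau\to\sL\le L(0)$ in probability. Hence for every $\delta>0$, with high probability,
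\begin{equation}\label{eq:pert}
t\int\chi(z)\,\dd\Pi_n^\tau\ge L(t\chi)-L(0)-\delta .
\end{equation}
Fix $g\in\R^2$ and let $z_t$ maximize $z\cdot g-\Phi(z)-t\chi(z)$. As $t\to0$, $z_t$ tends to the unique unperturbed maximizer $z_0=\nabla\Phi^*(g)$. Moreover
\[
-t\chi(z_0)\le(\Phi+t\chi)^*(g)-\Phi^*(g)\le-t\chi(z_t).
\]
By dominated convergence,
\[
\lim_{t\to0}\frac{L(t\chi)-L(0)}t=\int_\Lambda\rho\,\E\big[\chi(J/\sqrt\rho)\big]\dd x .
\]
Using \eqref{eq:pert} for small $t$ of both signs, we see that $\int\chi(z)\,\dd\Pi_n^\tau$ converges in probability to this value. Finally, $\int\chi(z)\,\dd\Pi_n^\tau-\int\chi(z)\,\dd\Pi_n=O(\sqrt\tau/\eps_n)\to0$.\qed

\subsection{Proof of Theorem~\ref{th:ode}}
Let $u$ and $A=\lim_{s\to\infty}u(s)/s^p\in(0,\infty)$ be given by Lemma~\ref{lem:ode}. For $0<t\le1$ and $\xi\in\R^2$, define
\[
U(t,\xi):=A^{-1}t^{p/2}\,u\big(|\xi|/\sqrt t\big).
\]
This function is of class $C^{1,2}$. Its Hessian $M=D^2U$ has the positive eigenvalues $A^{-1}t^{p/2-1}u''(s)$ and $A^{-1}t^{p/2-1}u'(s)/s$, where $s=|\xi|/\sqrt t$. By \eqref{eq:ode} and the inequality $pu-su'>0$,
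\begin{equation}\label{eq:MA}
\partial_tU=\tfrac12\sqrt{\det M}.
\end{equation}
Lemma~\ref{lem:ode} also gives $|\xi|^p\le U(t,\xi)\le C(1+|\xi|^p)$, and $U(t,\xi)\to|\xi_0|^p$ as $(t,\xi)\to(0,\xi_0)$. We have to show that $\gamma=U(1,0)=1/A$.

We use two elementary identities, valid for every positive definite $2\times2$ matrix $M$:
\begin{equation}\label{eq:alg}
\min_{\alpha\in\R}\big\langle M(e+\alpha e^\perp),e+\alpha e^\perp\big\rangle=\frac{\det M}{\langle Me^\perp,e^\perp\rangle},\qquad
\int_0^\pi\frac{\dd\theta}{\pi\langle Me,e\rangle}=\frac1{\sqrt{\det M}} .
\end{equation}

\medskip\noindent\textbf{Lower bound on $\gamma$.}
Let $G=\int\alpha e\,\dd B\in\cP$ and $J_t=\E[Z+G^\perp\,|\,\cF_t]$. This is a continuous martingale with integrand $e+\alpha e^\perp$, and $J_0=0$. By It\^o's formula, $U(1-t,J_t)$ has drift
\begin{equation}\label{eq:drift}
-\partial_tU+\frac12\int_0^\pi\big\langle M(e+\alpha e^\perp),e+\alpha e^\perp\big\rangle\frac{\dd\theta}\pi ,
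\end{equation}
which is nonnegative by \eqref{eq:MA} and \eqref{eq:alg}. Let $T_k$ be the minimum of $1-1/k$ and the first time at which $|J_t|=k$. Then $U(1,0)\le\E[U(1-T_k,J_{T_k})]$. By Doob's inequality and dominated convergence, the right side tends to $\E|Z+G^\perp|^p$. Hence $U(1,0)\le\gamma$.

\medskip\noindent\textbf{Upper bound on $\gamma$.}
Let $V(t,\cdot)$ be the Legendre transform of $U(t,\cdot)$. The map $\nabla U(t,\cdot)$ is a $C^1$ diffeomorphism onto $\R^2$ if $p>1$, and onto the open unit disc if $p=1$. On this range $V$ is of class $C^{1,2}$. At corresponding points we have $\partial_tV=-\partial_tU$ and $D^2V=M^{-1}$. Moreover $V\le\Phi^*$ and $V(1,0)=-U(1,0)$.

Fix $\lambda\in(0,1)$. Write $\lambda G_\star=\int\beta e\,\dd B$ and $G_t=\E[\lambda G_\star\,|\,\cF_t]$. If $p=1$, then $|G_t|\le\lambda$ for all $t$. The process
\[
V(1-t,G_t)-\int_0^t\!\!\int_0^\pi\beta\,\dd m
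\]
has drift
\[
\partial_tU+\int_0^\pi\Big(\frac{\beta^2}2\langle M^{-1}e,e\rangle-\beta\Big)\frac{\dd\theta}\pi\ \ge\ \partial_tU-\frac12\int_0^\pi\frac{\dd\theta}{\pi\langle M^{-1}e,e\rangle}=0 ,
\]
again by \eqref{eq:MA} and \eqref{eq:alg}. Define $T_k$ as before, with $G_t$ in place of $J_t$. Optional stopping and Jensen's inequality give
\[
\E\int_0^{T_k}\!\!\int_0^\pi\beta\,\dd m\le U(1,0)+\E[\Phi^*(G_{T_k})]\le U(1,0)+\E[\Phi^*(G_\star)].
\]
As $k\to\infty$, the left side tends to $\E\int\beta\,\dd m$, which equals $\lambda\,\E[Z\cdot G_\star]$ by \eqref{eq:ito}. Let $\lambda\uparrow1$ and use \eqref{eq:dual}. We obtain $\gamma\le U(1,0)$.

\medskip\noindent\textbf{Comparison with the Gaussian value.}
The vector $Z$ has covariance $\frac12I$, so $\E|Z|^p=\Gamma(1+\frac p2)$. Taking $\alpha=0$ in \eqref{eq:drift}, we find
\[
\Gamma(1+\tfrac p2)-\gamma=\E\int_0^1\Big(\tfrac14\operatorname{tr}M-\tfrac12\sqrt{\det M}\Big)(1-t,J_t)\,\dd t\ \ge0 .
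\]
Here $J_t$ is a nondegenerate Gaussian vector for $t>0$. So equality holds if and only if the two eigenvalues of $M$ coincide everywhere, that is, $u''=u'/s$. This forces $u=1+cs^2$ with $c>0$, hence $p=2$. Conversely, $1+s^2$ solves \eqref{eq:ode} for $p=2$.\qed

\appendix

\section{Lipschitz truncation}

\begin{lemma}\label{lem:trunc}
For every $\lambda\in(0,1)$ there is $C_\lambda<\infty$ with the following property. Let $f\in C_c^\infty(\R^2)$ and $v=(\|\nabla f\|_*-1)_+$. Then there is a function $\tilde f$, which is $(1+\lambda)$-Lipschitz for $\|\cdot\|$, such that $\|\nabla\tilde f-\nabla f\|_2\le C_\lambda\|v\|_2$.
\end{lemma}
\begin{proof}
Let $b\in(0,\frac12)$ and let $\mathcal Mv$ be the Hardy--Littlewood maximal function of $v$. Given $x\ne y$, let $\zeta$ be uniform in the disc of radius $b|x-y|$ around their midpoint. Then
\[
|f(x)-f(\zeta)|\le\tfrac12(1+Cb)\,\|x-y\|\Big(1+\int_0^1v\big(x+t(\zeta-x)\big)\,\dd t\Big).
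\]
For fixed $t$, the point $x+t(\zeta-x)$ is uniform in a disc of radius $tb|x-y|$. This disc lies inside the disc of radius $t|x-y|$ around $x$. So the mean of the integral is at most $b^{-2}\mathcal Mv(x)$. Adding the same bound for $y$, we get
\[
|f(x)-f(y)|\le(1+Cb)\,\|x-y\|\Big(1+\frac{\mathcal Mv(x)+\mathcal Mv(y)}{2b^2}\Big).
\]
Choose $b$ with $(1+Cb)(1+b)\le1+\lambda$. Then $f$ is $(1+\lambda)$-Lipschitz on the nonempty set $E=\{\mathcal Mv\le b^3\}$. Let $\tilde f$ be McShane's extension of $f|_E$, which has the same Lipschitz constant.

Almost everywhere on $E$ we have $\nabla\tilde f=\nabla f$. Outside $E$ we have $|\nabla\tilde f-\nabla f|\le C(1+v)$. Finally, $|E^c|\le Cb^{-6}\|v\|_2^2$ by the maximal inequality.
\end{proof}

\section{The profile equation}

\begin{lemma}\label{lem:ode}
Let $p\ge1$. Problem \eqref{eq:ode} has a unique solution $u\in C^2([0,\infty))$ with $u'>0$ on $(0,\infty)$. It satisfies $u''>0$ and $pu-su'>0$ on $[0,\infty)$. The ratio $u(s)/s^p$ decreases to a limit $A>0$. As $s\to\infty$, $u'(s)$ increases to $A$ if $p=1$, and to $\infty$ if $p>1$.
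\end{lemma}
\begin{proof}
Write $a(s)=u'(s)/s$ and $v=pu-su'$. The equation reads $(u'^2)'=2sv^2$. It is therefore equivalent to the fixed point problem
\[
a(s)=\Big(2\int_0^1r\,v(rs)^2\,\dd r\Big)^{1/2},\qquad v(s)=p+p\int_0^sr\,a(r)\,\dd r-s^2a(s).
\]
For small $s_0$ this is a contraction on $\{a\in C([0,s_0]):|a-p|\le\frac12\}$. We get local existence and uniqueness, with $a(0)=p$ and with $u''=v^2/a$ continuous up to $0$. In particular $\xi\mapsto u(|\xi|)$ is of class $C^2$ at the origin of $\R^2$.

For $s>0$ the function $u'$ is positive and nondecreasing, so the equation is regular there. We have
\[
v'=(p-1)u'-\frac{s^2v^2}{u'}\ \ge\ -\frac{s^2v}{u'}\,v ,
\]
so $v$ stays positive. Hence $u''>0$ and $su'<pu$. It follows that $u/s^p$ is decreasing, that $u$ and $u'$ are locally bounded, and that the solution is global.

It remains to show that $A>0$. The function $y=v/u\in(0,p)$ satisfies
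\[
sy'=(p-y)(p-1-y)-\frac{s^4y^2}{p-y}\ \le\ p^2-\frac{s^4y^2}p .
\]
Choose $K>p$ with $K^2/p>p^2+2K$. Then $y(1)<K$. At a first point $s>1$ where $y=K/s^2$, we would have $sy'<-2K\le s\,(K/s^2)'$, which is impossible. So $y\le K/s^2$ on $[1,\infty)$. Since $(\log(u/s^p))'=-y/s$ is integrable at infinity, $A>0$. The limit of $u'$ now follows from convexity and $u\sim As^p$.
\end{proof}

\begin{thebibliography}{CMOW22}

\bibitem[AKT84]{AKT84}
M.~Ajtai, J.~Koml\'os, G.~Tusn\'ady.
On optimal matchings.
\emph{Combinatorica} 4, 259--264, 1984.

\bibitem[AGT22]{AGT22}
L.~Ambrosio, M.~Goldman, D.~Trevisan.
On the quadratic random matching problem in two-dimensional domains.
\emph{Electron. J. Probab.} 27, 2022.

\bibitem[AST19]{AST19}
L.~Ambrosio, F.~Stra, D.~Trevisan.
A PDE approach to a 2-dimensional matching problem.
\emph{Probab. Theory Related Fields} 173, 433--477, 2019.

\bibitem[BB13]{BB13}
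F.~Barthe, C.~Bordenave.
Combinatorial optimization over two random point sets.
\emph{S\'eminaire de Probabilit\'es XLV}, Springer, 2013.

\bibitem[BC20]{BC20}
D.~Benedetto, E.~Caglioti.
Euclidean random matching in 2D for non-constant densities.
\emph{J. Stat. Phys.} 181, 854--869, 2020.

\bibitem[BL21]{BL21}
S.~Bobkov, M.~Ledoux.
A simple Fourier analytic proof of the AKT optimal matching theorem.
\emph{Ann. Appl. Probab.} 31, 2021.

\bibitem[Bou83]{Bou83}
J.~Bourgain.
Some remarks on Banach spaces in which martingale difference sequences are unconditional.
\emph{Ark. Mat.} 21, 163--168, 1983.

\bibitem[Bur84]{Bur84}
D.~L.~Burkholder.
Boundary value problems and sharp inequalities for martingale transforms.
\emph{Ann. Probab.} 12, 647--702, 1984.

\bibitem[CLPS14]{CLPS14}
S.~Caracciolo, C.~Lucibello, G.~Parisi, G.~Sicuro.
Scaling hypothesis for the Euclidean bipartite matching problem.
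\emph{Phys. Rev. E} 90, 012118, 2014.

\bibitem[CSZ23]{CSZ23}
F.~Caravenna, R.~Sun, N.~Zygouras.
The critical 2d Stochastic Heat Flow.
\emph{Invent. Math.} 233, 325--460, 2023.

\bibitem[CMOW22]{CMOW22}
G.~Chatzigeorgiou, P.~Morfe, F.~Otto, L.~Wang.
The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off.
Preprint, 2022.

\bibitem[DM90]{DM90}
B.~Dacorogna, J.~Moser.
On a partial differential equation involving the Jacobian determinant.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7, 1--26, 1990.

\bibitem[GMS10]{GMS10}
S.~Geiss, S.~Montgomery-Smith, E.~Saksman.
On singular integral and martingale transforms.
\emph{Trans. Amer. Math. Soc.} 362, 553--575, 2010.

\bibitem[GT21]{GT21}
M.~Goldman, D.~Trevisan.
Convergence of asymptotic costs for random Euclidean matching problems.
\emph{Probab. Math. Phys.} 2, 2021.

\bibitem[Led17]{Led17}
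M.~Ledoux.
On optimal matching of Gaussian samples.
\emph{Zap. Nauchn. Sem. POMI} 457, 226--264, 2017.

\bibitem[LS89]{LS89}
T.~Leighton, P.~Shor.
Tight bounds for minimax grid matching with applications to the average case analysis of algorithms.
\emph{Combinatorica} 9, 161--187, 1989.

\bibitem[M99]{M99}
S.~M\"uller.
A sharp version of Zhang's theorem on truncating sequences of gradients.
\emph{Trans. Amer. Math. Soc.} 351, 4585--4597, 1999.

\bibitem[OPW25]{OPW25}
F.~Otto, M.~Palmieri, C.~Wagner.
On minimizing curves in a Brownian potential.
Preprint, 2025.

\bibitem[T14]{T14}
M.~Talagrand.
\emph{Upper and Lower Bounds for Stochastic Processes.}
Springer, 2014.

\end{thebibliography}
\end{document}
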